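\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\many}[2][n]{{#2}_1, \ldots, {#2}_{#1}}
\newcommand{\mani}[1]{\many[n-1]{#1}}

\title[A Busemann--Petty inequality for random simplices]{A Busemann--Petty Inequality for the Convex Body Associated to Random Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haddad attached to convex bodies $L_1,\ldots,L_{n-1}$ a convex body $N_p$, and showed that the $L_p$ Busemann random simplex inequality amounts to a sharp upper bound for the volume of its polar. We prove the stronger, sharp lower bound for the volume of $N_p$ itself. It holds in every dimension, for every $p\geq1$ and for arbitrary bounded Borel sets, and we determine the equality cases. The main step is a reverse form of the Busemann--Straus--Grinberg inequality for central sections. Along the way we obtain a sharp comparison between the moments of orders $s$ and $s+2$ of the volume of a random simplex. We also strengthen the functional and dual inequalities of Haddad.
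\end{abstract}

\maketitle

\section{Introduction}

Let $\many L\subset\R^n$ be convex bodies, and pick a uniform random point in each of them. Together with the origin, these points span a random simplex. Write $D_k(\many[k]x)$ for the $k$-dimensional volume of the parallelepiped with edges $\many[k]x$. Up to normalization, the $p$-th moment of the volume of the simplex is
\[
I_p(\many L)=\int_{L_1}\cdots\int_{L_n}D_n(\many x)^p\,dx_1\cdots dx_n .
\]
The random simplex inequality, which goes back to Busemann \cite{Bu} for $p=1$ (see \cite{BMMP} for the general case and \cite{DPP,PP} for extensions), says that
\begin{equation}\label{rsi}
I_p(\many L)\geq b_{n,p}\prod_{i=1}^n\vol(L_i)^{\frac{n+p}n},
\end{equation}
with the constant that gives equality for the euclidean unit ball $B$.

For $p\geq 1$, the $L_p$ centroid body of $L$ has support function given by
\[
h(\Gamma_pL,\xi)^p=\frac1{c_{n,p}\vol(L)}\int_L|\langle x,\xi\rangle|^p\,dx ,
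\]
normalized by $\Gamma_pB=B$. Lutwak and Zhang \cite{LZ} found the sharp upper bound for the volume of the polar of $\Gamma_pL$. Lutwak, Yang and Zhang \cite{LYZ} then proved the stronger $L_p$ Busemann--Petty centroid inequality
\begin{equation}\label{bp}
\vol(\Gamma_pL)\geq\vol(L).
\end{equation}
For $p=1$ and $p=2$, classical formulas express $\vol(\Gamma_pL)$ through $I_p(L,\ldots,L)$, and so connect \eqref{rsi} with \eqref{bp}. Gardner \cite{Ga2} recently proved that these formulas fail for every other exponent.

Haddad \cite{Ha} introduced a body that encodes \eqref{rsi} for all $p\geq1$. It is defined by
\[
h(N_p(\mani L),\xi)^p=\int_{L_1}\cdots\int_{L_{n-1}}D_n(\mani x,\xi)^p\,dx_1\cdots dx_{n-1}.
\]
His main theorem \cite[Theorem 1.3]{Ha} is the following bound for the polar body, which is equivalent to \eqref{rsi}:
\begin{equation}\label{haddad}
\vol(N_p^\circ(\mani L))\leq a_{n,p}\prod_{i=1}^{n-1}\vol(L_i)^{-\frac{n+p}p},
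\qquad a_{n,p}=\Big(\frac{n+p}n\,b_{n,p}\Big)^{-\frac np}.
\end{equation}
This is the counterpart of the Lutwak--Zhang inequality. Our purpose is to prove the counterpart of \eqref{bp}. Let $\omega_n=\vol(B)$.

\begin{theorem}\label{thm_main}
Let $n\geq3$, $p\geq1$, and let $\mani L\subset\R^n$ be bounded Borel sets of positive volume. Then
\begin{equation}\label{main}
\vol(N_p(\mani L))\geq\frac{\omega_n^2}{a_{n,p}}\prod_{i=1}^{n-1}\vol(L_i)^{\frac{n+p}p}.
\end{equation}
Equality holds if and only if, up to null sets, the $L_i$ are dilates of one origin-symmetric ellipsoid.
\end{theorem}

By the Blaschke--Santal\'o inequality, $\vol(N_p^\circ)\leq\omega_n^2/\vol(N_p)$, strictly unless $N_p$ is an ellipsoid. Hence \eqref{main} implies \eqref{haddad}.

Three cases of \eqref{main} were available for convex bodies. For $n=2$ it is \eqref{bp}. For $p=2$ the body $N_2$ is an ellipsoid, so it is \eqref{haddad}. For $p=1$ the body $N_1$ is a multiple of the mixed projection body of $\Gamma_1L_1,\ldots,\Gamma_1L_{n-1}$. In that case \eqref{main} follows from \eqref{bp}, Lutwak's inequality for mixed projection bodies \cite{Lu1} and Petty's conjectured projection inequality. Proofs of the latter appeared in 2026, in \cite{CFLXX} for $n=3$ and in \cite{OA} for $n\geq4$; we do not use them. We know of no earlier proof of \eqref{main} in the remaining cases.

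We deduce Theorem \ref{thm_main} from an inequality for central sections. For a subset $L$ of an $m$-dimensional euclidean space, put $v(L)=\vol_m(L)/\omega_m$.

\begin{definition}
Let $\many[m]L$ be bounded Borel subsets of an $m$-dimensional euclidean space with unit ball $B$. For $s\geq0$ we set
\[
R_s(\many[m]L)=\left(\frac{I_s(\many[m]L)}{I_s(B,\ldots,B)}\right)^{\frac1{m+s}}.
\]
\end{definition}

Thus $R_0=\prod v(L_i)^{1/m}$, and \eqref{rsi} reads $R_p\geq R_0$. Below, $dE$ is the invariant probability measure on the Grassmannian $\Gr(n,k)$, and for sections by $E$ both $v$ and $R_s$ are computed inside $E$.

\begin{theorem}\label{thm_sections}
Let $2\leq k\leq n-1$ and $s>n-k$, and let $\many[k]L\subset\R^n$ be bounded Borel sets of positive volume. Then
\begin{equation}\label{sections}
\int_{\Gr(n,k)}R_s(L_1\cap E,\ldots,L_k\cap E)^n\,dE\geq\prod_{i=1}^kv(L_i).
\end{equation}
Equality holds if and only if, up to null sets, the $L_i$ are dilates of one origin-symmetric ellipsoid.
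\end{theorem}

At $s=n-k$ the two sides of \eqref{sections} are always equal, by the Blaschke--Petkantschin formula. At $s=0$ the \emph{opposite} inequality holds: it is the inequality of Busemann--Straus \cite{BS} and Grinberg \cite{Gr}. Other inequalities combining sections with random simplices can be found in \cite{DPP,LiZa}.

To see the connection with Theorem \ref{thm_main}, let $W_p=W_p(\mani L)$ be the star set with radial function
\begin{equation}\label{defW}
r_{W_p}(u)=R_{p+1}(L_1\cap u^\perp,\ldots,L_{n-1}\cap u^\perp),\qquad u\in S^{n-1}.
\end{equation}
We shall see that $N_p(\mani L)$ is a dilate of $\Gamma_pW_p$, while \eqref{sections} gives $v(W_p)\geq\prod v(L_i)$. In this way the centroid inequality \eqref{bp} yields the random simplex inequality for every $p\geq 1$.

We prove \eqref{sections} directly for $s\leq n-k+2$. Larger exponents are reached by the next result, which is a refinement of \eqref{rsi} in its own right.

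\begin{theorem}\label{thm_moments}
For all $m\geq1$, $s\geq0$ and all bounded Borel sets $\many[m]L\subset\R^m$,
\[
R_s(\many[m]L)\leq R_{s+2}(\many[m]L).
\]
\end{theorem}

Both sides agree when the $L_i$ are dilates of an origin-symmetric ellipsoid.

For non-negative functions $l_i$, the body $N_p(\mani l)$ is defined by integrating against $l_i(x_i)\,dx_i$ in place of integrating over $L_i$. The following strengthens \cite[Theorem 1.5]{Ha} in the same way as \eqref{main} strengthens \eqref{haddad}. Here $\lambda'$ is the conjugate exponent of $\lambda$, and $m_{n,p,\lambda}$ is the constant in the moment inequality \eqref{moment} below.

\begin{corollary}\label{cor_functions}
Let $n\geq 3$, $p\geq1$ and $\lambda\in(\frac n{n+p},1)\cup(1,\infty]$. If $\mani l$ are non-zero, non-negative continuous functions with compact support, then
\[
\vol(N_p(\mani l))\geq\frac{\omega_n^2}{a_{n,p}}\,m_{n,p,\lambda}^{\frac{n(n-1)}p}\prod_{i=1}^{n-1}\|l_i\|_1^{\frac{n+p\lambda'}p}\|l_i\|_\lambda^{-\lambda'},
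\]
and the constant is sharp.
\end{corollary}

Haddad also considered the dual functional $\tilde I_p(\many L)$, the integral of $D_n^p$ against the $L_p$ surface area measures $S_{p,L_1},\ldots,S_{p,L_n}$. He bounded it below by $p$-affine surface areas \cite[Theorem 1.8]{Ha}, which vanish on polytopes, and asked for a bound by volumes. We obtain the volume in one factor, and Lutwak's $p$-geominimal surface area $G_p$ in the others.

\begin{corollary}\label{cor_dual}
Let $n\geq3$, $p\geq1$, and let $\many L$ be convex bodies with the origin in their interiors. Then
\[
\frac{\tilde I_p(\many L)}{\tilde I_p(B,\ldots,B)}\geq v(L_n)^{\frac{n-p}n}\prod_{i=1}^{n-1}\frac{G_p(L_i)}{n\omega_n}.
\]
\end{corollary}

The right-hand side is positive for polytopes too. When $L_n$ has its centroid at the origin, the corollary contains Haddad's bound, by \eqref{geominimal} below.

Section \ref{sec_notation} collects notation and the known results that we use. Theorem \ref{thm_moments} is proved in Section \ref{sec_moments}, and Theorem \ref{thm_sections} in Section \ref{sec_sections}. Section \ref{sec_main} contains the proofs of Theorem \ref{thm_main} and its corollaries. Section \ref{sec_open} states what we leave open.

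\section{Notation and Preliminaries}\label{sec_notation}

Our general reference for convex geometry is \cite{Sc}. From now on a \emph{set} is a bounded Borel set. Spheres and Grassmannians carry their invariant \emph{probability} measures, and $0\cdot\infty=0$.

A \emph{star set} in $\R^m$ is a set $K=\{tu: u\in S^{m-1},\ 0\leq t\leq r_K(u)\}$, where the radial function $r_K\geq0$ is bounded and Borel. We extend $r_K$ to be homogeneous of degree $-1$ and write $\|x\|_K=1/r_K(x)\in(0,\infty]$ for $x\neq0$. Then $v(K)=\int r_K^m\,du$. Inequality \eqref{bp} is proved in \cite{LYZ} for positive continuous radial functions. It extends to star sets of positive volume, since $r_K$ is a bounded almost everywhere limit of such functions.

Let $l\geq0$ be a bounded Borel function on $\R^m$ with compact support, and let $q\geq0$. Following Ball \cite{Ba}, define a star set $K_ql$ by
\[
r_{K_ql}(u)^{m+q}=(m+q)\int_0^\infty l(tu)\,t^{m+q-1}\,dt .
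\]
We write $K_qL$ when $l$ is the indicator function of a set $L$. By polar coordinates,
\begin{equation}\label{star1}
\int l\,\phi=\int_{K_ql}\phi
\end{equation}
for every Borel function $\phi\geq0$ that is positively homogeneous of degree $q$.

\begin{lemma}\label{lem_star}
If $0\leq s<q$, then $K_sL\subseteq K_qL$. In particular $v(L)\leq v(K_qL)$, with equality only if $L=K_qL$ up to a null set.
\end{lemma}

\begin{proof}
Fix $u$ and let $T=\{t>0:tu\in L\}$, $a=r_{K_sL}(u)$. Then
\[
\frac{r_{K_qL}(u)^{m+q}-a^{m+q}}{m+q}=\int_0^\infty(1_T-1_{[0,a]})(t)\,(t^{q-s}-a^{q-s})\,t^{m+s-1}dt\geq0,
\]
with equality only if $T=[0,a]$ up to a null set. Finally, $v(K_0L)=v(L)$.
\end{proof}

Let $1\leq k<n$ and $p\geq0$. For sets $\many[k]L\subset\R^n$ and a Borel function $g\geq0$ on $\Gr(n,k)$, put
\[
J(\many[k]L;g)=\frac{\int_{L_1}\cdots\int_{L_k}g(\spn(\many[k]x))\,D_k(\many[k]x)^p\,dx_1\cdots dx_k}{\int_B\cdots\int_BD_k(\many[k]x)^p\,dx_1\cdots dx_k}.
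\]
The Blaschke--Petkantschin formula \cite[Theorem 7.2.1]{SW} states that
\[
\int_{(\R^n)^k}\Phi=c(n,k)\int_{\Gr(n,k)}\int_{E^k}\Phi\,D_k^{n-k}\,dE
\]
for Borel $\Phi\geq0$. Therefore
\begin{equation}\label{BPk}
J(\many[k]L;g)=\int_{\Gr(n,k)}g(E)\,R_{p+n-k}(L_1\cap E,\ldots,L_k\cap E)^{n+p}\,dE ,
\end{equation}
where the constant is identified by taking $L_i=B$ and $g=1$. If $\mani x\in u^\perp$ and $|u|=1$, then $D_n(\mani x,\xi)=D_{n-1}(\mani x)|\langle u,\xi\rangle|$. So \eqref{BPk} with $k=n-1$ and $g(u^\perp)=|\langle u,\xi\rangle|^p$ gives, for $n\geq2$ and $p\geq0$,
\begin{equation}\label{NW}
\int_{L_1}\cdots\int_{L_{n-1}}D_n(\mani x,\xi)^p\,dx_1\cdots dx_{n-1}=c\int_{W_p}|\langle w,\xi\rangle|^p\,dw .
\end{equation}
Here $W_p$ is defined by \eqref{defW}, and $c>0$ depends only on $n$ and $p$. Note that $W_p(B,\ldots,B)=B$.

Besides \eqref{bp}, the proofs of the three theorems use the following inequalities.

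\smallskip
\emph{Blaschke--Santal\'o} \cite[Section 10.5]{Sc}. For an origin-symmetric convex body $Z$ we have $v(Z)v(Z^\circ)\leq1$, with equality only for ellipsoids.

\smallskip
\emph{Busemann--Straus--Grinberg} (\cite{BS,Gr}, and \cite{Ga1} for Borel sets). If $2\leq k\leq n-1$ and $L\subset\R^n$ is a set of positive volume, then
\begin{equation}\label{grinberg}
\int_{\Gr(n,k)}v(L\cap E)^n\,dE\leq v(L)^k .
\end{equation}
Equality holds if and only if $L$ is an origin-symmetric ellipsoid up to a null set.

\smallskip
\emph{Riesz} \cite[Theorems 3.7 and 3.9]{LL}. Let $f,\psi\geq0$ have superlevel sets of finite measure, and let $f^*,\psi^*$ be their symmetric decreasing rearrangements. Then
\begin{equation}\label{riesz}
\iint f(x)\psi(x'-x)f(x')\,dx\,dx'\leq\iint f^*(x)\psi^*(x'-x)f^*(x')\,dx\,dx'.
\end{equation}
If $\psi$ is radial and strictly decreasing, and the two sides are finite and equal, then $f$ is almost everywhere a translate of $f^*$.

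\smallskip
For the corollaries we need two more facts. The first is the moment inequality of Lutwak, Yang and Zhang \cite[Lemma 4.1]{LYZ2}. For $l$, $p$, $\lambda$ as in Corollary \ref{cor_functions} and a centered euclidean ball $C$,
\begin{equation}\label{moment}
\frac{n+p}n\int l(x)\|x\|_C^p\,dx\geq m_{n,p,\lambda}\|l\|_1^{\frac{n+p\lambda'}n}\|l\|_\lambda^{-\frac{p\lambda'}n}\vol(C)^{-\frac pn},
\end{equation}
where $m_{n,p,\lambda}>0$ denotes the best constant. The second is the $L_p$ Minkowski inequality \cite{Lu2}. For convex bodies $L,C$ with the origin in their interiors, and $dS_{p,L}=h_L^{1-p}dS_L$,
\begin{equation}\label{minkowski}
\int h_C^p\,dS_{p,L}\geq n\omega_n\,v(L)^{\frac{n-p}n}v(C)^{\frac pn}.
\end{equation}
The $p$-geominimal surface area \cite{Lu3} is
\[
G_p(L)=\inf_C\ v(C^\circ)^{\frac pn}\int h_C^p\,dS_{p,L}.
\]
It is related to the $p$-affine surface area $\Omega_p$ and to the volume by
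\begin{equation}\label{geominimal}
\Big(\frac{\Omega_p(L)}{n\omega_n}\Big)^{\frac{n+p}n}\leq\frac{G_p(L)}{n\omega_n}\leq v(L)^{\frac{n-p}n},
\end{equation}
where for the second inequality the centroid of $L$ is at the origin \cite{Lu3}.

\section{Moments of Random Simplices}\label{sec_moments}

We begin with a bilinear version of Theorem \ref{thm_moments}. For sets $A,L\subset\R^m$ and $s\geq0$, let
\[
Q_s(A,L)=\left(\frac{\int_A\int_L|\langle x,y\rangle|^s\,dy\,dx}{\int_B\int_B|\langle x,y\rangle|^s\,dy\,dx}\right)^{\frac1{m+s}}.
\]
The proof of the next lemma estimates the curvature of a centroid body by means of a matrix of inertia. For $\Gamma_1$ this idea goes back to Petty \cite{Pe}.

\begin{lemma}\label{lem_bilinear}
For $m\geq2$ and $s\geq0$ we have $Q_s(A,L)\leq Q_{s+2}(A,L)$.
\end{lemma}

\begin{proof}
Put $q=s+2$. We may assume that $A$ has positive volume. We may also assume that $L$ is a star set. Indeed, by \eqref{star1} and Lemma \ref{lem_star}, replacing $L$ by $K_sL$ preserves $Q_s$ and does not increase $Q_q$. For $t\in\{s,q\}$ define
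\[
H_t(y)=\frac{\int_A|\langle x,y\rangle|^t\,dx}{\int_B|\langle x,e_1\rangle|^t\,dx},
\qquad\text{so that}\qquad
Q_t(A,L)^{m+t}=\int_{S^{m-1}}r_L^{m+t}H_t\,du .
\]
Fix $u\in S^{m-1}$ and consider the positive definite matrix
\[
M_A=\int_A|\langle x,u\rangle|^s\,x\otimes x\,dx .
\]

We first show that
\begin{equation}\label{inertia}
H_s(u)^{m+q}\leq H_q(u)^s\,\frac{\det M_A}{\det M_B}.
\end{equation}
Take coordinates with $u=e_1$. Let $T$ be lower triangular with positive diagonal and first entry $a$, so that $\langle Tx,u\rangle=a\langle x,u\rangle$. Replacing $A$ by $TA$ multiplies $H_t(u)$ by $a^t\det T$, and
\[
M_{TA}=a^s(\det T)\,TM_AT^{\mathsf T}.
\]
Both sides of \eqref{inertia} are therefore multiplied by $(a^s\det T)^{m+q}$. By Cholesky factorization we can choose $T$ so that $M_{TA}$ is a multiple of $M_B$, and after scaling $T$ the multiple is $1$. So we may assume $M_A=M_B$. Comparing the $(1,1)$ entries gives $H_q(u)=1$. Comparing traces gives $\int_A|x|^2d\nu=\int_B|x|^2d\nu$, where $d\nu=|\langle x,u\rangle|^sdx$. Hence
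\[
\nu(A)-\nu(B)=\int(1_A-1_B)(1-|x|^2)\,d\nu\leq0 .
\]
This says $H_s(u)\leq1$, and \eqref{inertia} follows.

We return to the original set $A$ and compute the determinant. As $q\geq2$, the function $h=H_q^{1/q}$ is $C^2$ away from the origin. It is the support function of an origin-symmetric convex body $Z$. Let $f_Z(u)$ be the determinant of the Hessian $\nabla^2h(u)$ restricted to $u^\perp$. We have
\[
\nabla^2H_q=qh^{q-1}\nabla^2h+q(q-1)h^{q-2}\,\nabla h\otimes\nabla h .
\]
By homogeneity $\nabla^2h(u)u=0$ and $\langle\nabla h(u),u\rangle=h(u)$. So the $(1,1)$ entry of $\nabla^2H_q(u)$ is $q(q-1)h^q$, and its Schur complement is $qh^{q-1}\nabla^2h|_{u^\perp}$. Thus, at $u$,
\[
\det\nabla^2H_q=q^m(q-1)\,H_q^m\,h^{1-m}f_Z .
\]
On the other hand, $\nabla^2H_q(u)$ is $M_A$ times a constant depending only on $m$ and $s$. For $A=B$ we have $H_q=h=f_Z=1$ on the sphere. It follows that
\[
\frac{\det M_A}{\det M_B}=H_q^m\,h^{1-m}f_Z .
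\]
In particular $f_Z>0$, so $f_Z$ is the curvature function of $Z$ and $v(Z)=\int hf_Z\,du$. Also $v(Z^\circ)=\int h^{-m}du$.

Inserting the last identity in \eqref{inertia}, we obtain on $S^{m-1}$
\[
r_L^{m+s}H_s\leq\big(r_L^{m+q}H_q\big)^{\frac{m+s}{m+q}}\,(hf_Z)^{\frac1{m+q}}\,(h^{-m})^{\frac1{m+q}}.
\]
The three exponents add up to $1$. The H\"older and Blaschke--Santal\'o inequalities now give
\[
Q_s(A,L)^{m+s}\leq Q_q(A,L)^{m+s}\big(v(Z)v(Z^\circ)\big)^{\frac1{m+q}}\leq Q_q(A,L)^{m+s}.\qedhere
\]
\end{proof}

The closest earlier result that we know is Ball's conjectured inequality $Q_2(A,A^\circ)\leq1$ for symmetric convex bodies, proved by B\"or\"oczky, Patsalos and Saroglou \cite{BPS} with Yao--Yao partitions. Iterating the lemma recovers it, because $\limsup_{s\to\infty}Q_s(A,A^\circ)\leq1$.

\begin{proof}[Proof of Theorem \ref{thm_moments}]
We use induction on $m$, for all $s\geq0$ at once. For $m=1$, the number $R_s(L)$ is the power mean of order $1+s$ of the two numbers $r_{K_sL}(\pm1)$. It is non-decreasing in $s$, by Lemma \ref{lem_star} and the monotonicity of power means.

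Let $m\geq2$ and write $W_t=W_t(\many[m-1]L)$. Integrating \eqref{NW} over $\xi\in L_m$ and dividing by the same identity for balls, we get
\[
R_t(\many[m]L)=Q_t(W_t,L_m),\qquad t\geq0.
\]
The induction hypothesis, applied with exponent $s+1$ in each hyperplane, says that $W_s\subseteq W_{s+2}$. By Lemma \ref{lem_bilinear},
\[
Q_s(W_s,L_m)\leq Q_{s+2}(W_s,L_m)\leq Q_{s+2}(W_{s+2},L_m).\qedhere
\]
\end{proof}

\section{Random Simplex Inequality for Sections}\label{sec_sections}

In this section $n\geq3$ and $d=n-1$. Until the last step we fix $0<p\leq2$. The plan is to fix one vertex of the simplex and to project the remaining ones along it.

Let $P_u$ be the orthogonal projection onto $u^\perp$. For a star set $L\subset\R^n$ of positive volume and $u\in S^{n-1}$, define a star set $L^u\subset u^\perp$ by
\[
r_{L^u}(\theta)^{d+p}=\frac{\int_\R r_L(\theta+tu)^{n+p}\,dt}{\int_\R(1+t^2)^{-\frac{n+p}2}\,dt},\qquad\theta\in S^{n-1}\cap u^\perp .
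\]
Let $\phi:u^\perp\to[0,\infty]$ be Borel and positively homogeneous of degree $p$. In the coordinates $x=a(\theta+tu)$ with $a>0$, Lebesgue measure is a constant multiple of $a^{n-1}da\,dt\,d\theta$. Integrating first in $a$ and then in $t$, we find
\begin{equation}\label{projection}
\frac{\int_L\phi(P_ux)\,dx}{\int_B|P_ux|^p\,dx}
=\int_{S^{n-1}\cap u^\perp}\phi\;r_{L^u}^{d+p}\,d\theta
=\frac{\int_{L^u}\phi(y)\,dy}{\int_{B\cap u^\perp}|y|^p\,dy}.
\end{equation}
In particular $v(L^u)>0$, where $v$ is computed in $u^\perp$.

The next lemma says that the sets $L^u$ are large on average. The first half of its proof is the case $\lambda=2$ of the moment inequality of \cite{LYZ2}. The second half writes the $L^2$ norm of an X-ray transform as a Riesz energy, a classical device (see \cite{BL}). The use of a kernel built from a star set, to obtain an affine inequality, follows Haddad and Ludwig \cite{HL}. The point is to choose a profile $F$ for which both halves are sharp.

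\begin{lemma}\label{lem_xray}
Let $0<p\leq2$, and let $A,L\subset\R^n$ be star sets with $v(A)=v(L)=1$. Then
\[
\varepsilon(A,L):=\int_{S^{n-1}}r_A(u)^{d}\,v(L^u)^{-\frac{d+p}p}\,du\leq1 .
\]
If equality holds and $A$ is an origin-symmetric ellipsoid up to a null set, then $L=A$ up to a null set.
\end{lemma}

\begin{proof}
Define
\[
F(t)=\frac p\pi\int_0^{\sqrt{1-t^2}}(t^2+z^2)^{\frac p2-1}\,dz\quad\text{for }0<t<1,
\]
and $F=0$ on $[1,\infty]$. Since $p\leq2$, the function $F$ is strictly decreasing on $(0,1]$. Let $f(x)=F(\|x\|_L)$. As $v(L)=1$, its rearrangement is $f^*(x)=F(|x|)$. For $y\in u^\perp$ put
\[
g_u(y)=\int_\R f(y+tu)\,dt,\qquad g_0(y)=\int_\R f^*(y+tu)\,dt .
\]
For $|y|<1$, polar coordinates in the half-plane of the variables $(t,z)$ give
\[
g_0(y)=p\int_0^{\sqrt{1-|y|^2}}(|y|^2+a^2)^{\frac p2-1}a\,da=1-|y|^p .
\]
So $g_0=(1-|y|^p)_+$.

Fix $u$, and write $K=L^u$ and $w=v(K)$. Clearly $\int g_u=\int f=\int f^*=\int g_0$. On $p$-homogeneous functions, integration against $f$ equals integration over $L$ times a constant depending only on $n$ and $p$. So \eqref{projection} with $\phi=\|\cdot\|_K^p$ gives
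\[
\int_{u^\perp}g_u(y)\|y\|_K^p\,dy=w\int_{u^\perp}g_0(y)|y|^p\,dy .
\]
Consider the test function $\chi(y)=(1-\|y\|_K^p/w)_+$. It satisfies
\begin{gather*}
\int g_u\chi\geq\int g_u(y)\big(1-\|y\|_K^p/w\big)\,dy=\int g_0(y)(1-|y|^p)\,dy=\int g_0^2,\\
\int\chi^2=v(w^{1/p}K)\int g_0^2=w^{\frac{d+p}p}\int g_0^2 .
\end{gather*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
v(L^u)^{-\frac{d+p}p}\leq\frac{\int g_u^2}{\int g_0^2}.
\end{equation}

Next, $\int g_u^2=2\int_0^\infty\int_{\R^n}f(x)f(x+tu)\,dx\,dt$. Since $r_A(tu)^d\,t^{n-1}=r_A(u)^d$, polar coordinates yield
\[
\int_{S^{n-1}}r_A(u)^d\Big(\int g_u^2\Big)du=\frac2{n\omega_n}\iint f(x)\,r_A(x'-x)^d\,f(x')\,dx\,dx'=:\mathcal E(A,L).
\]
As $v(A)=1$, the rearrangement of $r_A^d$ is $|x|^{-d}$. By \eqref{riesz},
\[
\mathcal E(A,L)\leq\mathcal E(B,B)=\int g_0^2 .
\]
Together with \eqref{CS}, this proves $\varepsilon(A,L)\leq1$.

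Suppose that equality holds and $A$ is an ellipsoid as in the statement. Then $\mathcal E(A,L)=\mathcal E(B,B)$. Since $\mathcal E(TA,TL)=\mathcal E(A,L)$ whenever $\det T=1$, we may assume $A=B$. By the equality case of \eqref{riesz}, $f=f^*(\cdot-x_0)$ almost everywhere, for some $x_0$. Comparing level sets gives $tL=x_0+tB$ up to a null set, for every $0<t<1$. This forces $x_0=0$ and $L=B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sections}]
Write $s=p+n-k$ with $p>0$. Suppose first that $p\leq2$ and that the $L_i$ are star sets. We prove the following by induction on $k$, for all dimensions $n>k$ at once.

\begin{claim*}
Let $\many[k]L\subset\R^n$ be star sets of positive volume, $1\le k<n$. Let $\varrho$ be a Borel function on $\Gr(n,k)$ lying between two positive constants. Then
\[
J(\many[k]L;\varrho^{-p})\geq\Big(\int\varrho^n\,dE\Big)^{-\frac pn}\prod_{i=1}^kv(L_i)^{\frac{n+p}n}.
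\]
\end{claim*}

For $k=1$ the left-hand side is $\int r_{L_1}(u)^{n+p}\varrho(\R u)^{-p}\,du$, and the claim is H\"older's inequality.

Let $k\geq2$. Both sides are homogeneous of degree $n+p$ in each $L_i$, so we may assume $v(L_i)=1$. For $u\in S^{n-1}$ and a $(k-1)$-dimensional subspace $E'\subset u^\perp$, put
\[
\varrho_u(E')=\varrho(\R u+E'),\qquad\Psi(u)=\int\varrho_u(E')^d\,dE' .
\]
If $x_1=tu$ with $t>0$, then
\begin{gather*}
D_k(\many[k]x)=t\,D_{k-1}(P_ux_2,\ldots,P_ux_k),\\
\spn(\many[k]x)=\R u+\spn(P_ux_2,\ldots,P_ux_k).
\end{gather*}
The integrand defining $J$ is thus $p$-homogeneous in each $P_ux_i$. We use polar coordinates for $x_1$ and \eqref{projection} for $x_2,\ldots,x_k$. Then we apply the induction hypothesis in $u^\perp$, where the functional $J$ is denoted by $J_{u^\perp}$. This gives
\begin{align*}
J(\many[k]L;\varrho^{-p})
&=\int_{S^{n-1}}r_{L_1}(u)^{n+p}\,J_{u^\perp}(L_2^u,\ldots,L_k^u;\varrho_u^{-p})\,du\\
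&\geq\int_{S^{n-1}}r_{L_1}(u)^{n+p}\,\Psi(u)^{-\frac pd}\prod_{i=2}^kv(L_i^u)^{\frac{d+p}d}\,du .
\end{align*}
The constant in the first line is $1$, as the case $L_i=B$, $\varrho=1$ shows.

Consider the probability measure $d\tau=r_{L_1}^n\,du$. On $\{r_{L_1}>0\}$ define
\[
\alpha_1=r_{L_1}^{k-n}\,\Psi,\qquad\alpha_i=r_{L_1}^{-1}\,v(L_i^u)^{-\frac{d+p}p}\quad(2\leq i\leq k).
\]
The total power of $r_{L_1}$ in $\alpha_1\cdots\alpha_k$ is $-d$. So the last integral equals
\[
\int(\alpha_1\cdots\alpha_k)^{-\frac pd}\,d\tau\geq\exp\Big(-\frac pd\sum_{i=1}^k\int\log\alpha_i\,d\tau\Big)\geq\prod_{i=1}^k\Big(\int\alpha_i\,d\tau\Big)^{-\frac pd},
\]
where we used Jensen's inequality twice. For $i\geq2$ we have $\int\alpha_i\,d\tau=\varepsilon(L_1,L_i)$. For $i=1$, note that the pair $(u,\R u+E')$ can also be generated by choosing first $E\in\Gr(n,k)$ and then $u\in S^{n-1}\cap E$, both uniformly. Hence, by H\"older's inequality,
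\[
\int\alpha_1\,d\tau=\int r_{L_1}^k\Psi\,du=\int v(L_1\cap E)\,\varrho(E)^d\,dE\leq\gamma\Big(\int\varrho^n\,dE\Big)^{\frac dn},
\]
where $\gamma^n=\int v(L_1\cap E)^n\,dE$. Altogether,
\begin{equation}\label{refined}
J(\many[k]L;\varrho^{-p})\geq\delta^{-\frac pd}\Big(\int\varrho^n\,dE\Big)^{-\frac pn},
\qquad\delta=\gamma\prod_{i=2}^k\varepsilon(L_1,L_i).
\end{equation}
By \eqref{grinberg} and Lemma \ref{lem_xray}, every factor of $\delta$ is at most $1$. This proves the Claim.

Now let $R(E)=R_s(L_1\cap E,\ldots,L_k\cap E)$, which is a bounded function. We keep the normalization $v(L_i)=1$, as both sides of \eqref{sections} are homogeneous of degree $n$ in each $L_i$. Take $\varrho=R+\eta$ with $\eta>0$. By \eqref{BPk}, the left-hand side of \eqref{refined} is $\int R^{n+p}\varrho^{-p}\leq\int\varrho^n$. Letting $\eta\to0$ we obtain
\[
\Big(\int R^n\,dE\Big)^{\frac{n+p}n}\geq\delta^{-\frac pd}\geq1,
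\]
which is \eqref{sections}. If equality holds, then every factor of $\delta$ equals $1$. So $L_1$ is an origin-symmetric ellipsoid by \eqref{grinberg}, and $L_i=L_1$ by Lemma \ref{lem_xray}, all up to null sets.

Next let the $L_i$ be arbitrary sets, still with $p\leq2$. Since $n+p=k+s$, we have $(K_pL_i)\cap E=K_s(L_i\cap E)$, the latter being formed inside $E$. By \eqref{star1}, replacing $L_i$ by $K_pL_i$ does not change the left-hand side of \eqref{sections}. By Lemma \ref{lem_star} it increases the right-hand side strictly, unless $L_i=K_pL_i$ up to a null set. The inequality and the necessity of the equality condition follow.

If $p>2$, write $p=p_0+2j$ with $0<p_0\leq2$ and $j\in\mathbb N$. Theorem \ref{thm_moments} gives $R_s\geq R_{s-2j}$ in every subspace $E$. So \eqref{sections} for $s$ follows from \eqref{sections} for $s-2j$, and equality for $s$ implies equality for $s-2j$.

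Conversely, let $L_i=t_iC$ for an origin-symmetric ellipsoid $C$. By \eqref{BPk}, null sets play no role. A linear change of variables in $E$ gives $R(E)=t_1\cdots t_k\,v(C\cap E)$. Equality in \eqref{sections} then follows from equality in \eqref{grinberg}.
\end{proof}

\section{The Volume of $N_p$, Functional and Dual Inequalities}\label{sec_main}

The body $N_p(B,\ldots,B)$ is a ball, and we denote its radius by $\kappa$. Since \eqref{haddad} is an equality for balls, \eqref{main} can be written as
\begin{equation}\label{main2}
v(N_p(\mani L))\geq\kappa^n\prod_{i=1}^{n-1}v(L_i)^{\frac{n+p}p}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Theorem \ref{thm_sections} with $k=n-1$ and $s=p+1$ says that
\begin{equation}\label{volW}
v(W_p)\geq\prod_{i=1}^{n-1}v(L_i)>0 .
\end{equation}
Identity \eqref{NW}, with its constant identified by the case of balls, reads
\[
N_p(\mani L)=\kappa\,v(W_p)^{\frac1p}\,\Gamma_pW_p .
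\]
By \eqref{bp} and \eqref{volW},
\[
v(N_p(\mani L))\geq\kappa^n\,v(W_p)^{\frac{n+p}p}\geq\kappa^n\prod_{i=1}^{n-1}v(L_i)^{\frac{n+p}p}.
\]
Equality here forces equality in \eqref{volW}, so the $L_i$ are as stated.

Conversely, both sides of \eqref{main2} have the same homogeneity in each $L_i$. Moreover $N_p(TL_1,\ldots,TL_{n-1})=T^{-\mathsf T}N_p(\mani L)$ when $\det T=1$. Equality for $B$ therefore gives equality for dilates of any origin-symmetric ellipsoid.
\end{proof}

There is also an endpoint $p=\infty$, at which no convex hull is needed. For compact sets $L_i$ of positive volume, let
\[
W_\infty=\{t\,x_1\wedge\cdots\wedge x_{n-1}:x_i\in L_i,\ |t|\leq1\}\subset\R^n,
\]
where the wedge denotes the vector product. Its radial function at $u$ is the maximum of $D_{n-1}$ over the sections $L_i\cap u^\perp$, or $0$ if one of them is empty. By Theorem \ref{thm_moments}, $r_{W_1}\leq\lim_{j}r_{W_{1+2j}}\leq r_{W_\infty}$. So \eqref{volW} gives $v(W_\infty)\geq\prod v(L_i)$, with equality for centered balls.

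\begin{proof}[Proof of Corollary \ref{cor_functions}]
By \eqref{star1}, $N_p(\mani l)=N_p(K_pl_1,\ldots,K_pl_{n-1})$. Fix $l=l_i$, let $K=K_pl$, and let $C$ be the centered ball with the volume of $K$. For each $t>0$ we have $\int_{tK}l\leq\int_{tC}l^*$, while $\int l=\int l^*$. So \eqref{star1} and the layer cake formula give
\[
\vol(K)=\frac{n+p}n\int l(x)\|x\|_K^p\,dx\geq\frac{n+p}n\int l^*(x)\|x\|_C^p\,dx .
\]
Applying \eqref{moment} to $l^*$, we get
\begin{equation}\label{volK}
\vol(K)^{\frac{n+p}p}\geq m_{n,p,\lambda}^{\frac np}\|l\|_1^{\frac{n+p\lambda'}p}\|l\|_\lambda^{-\lambda'}.
\end{equation}
The inequality now follows from Theorem \ref{thm_main}.

For radial $l_i$ the sets $K_pl_i$ are balls, so \eqref{main} is an equality and \eqref{volK} is the same as \eqref{moment}. By rearrangement, the best constant in \eqref{moment} is approached by radial functions. Hence our constant is sharp.
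\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dual}]
For finite measures $\many\mu$ on $S^{n-1}$ write
\[
\Delta(\many\mu)=\int\cdots\int D_n^p\,d\mu_1\cdots d\mu_n .
\]
For a star set $M$ let $d\mu_M=r_M^{n+p}du$, and put $\Delta_0=\Delta(\mu_B,\ldots,\mu_B)$. Then $\tilde I_p(B,\ldots,B)=(n\omega_n)^n\Delta_0$.

Suppose that none of $\mu_2,\ldots,\mu_n$ is concentrated on a great subsphere. Then there is an origin-symmetric convex body $C$ such that $\Delta(\mu,\mu_2,\ldots,\mu_n)=\int h_C^p\,d\mu$ for every $\mu$. The body $M=v(C^\circ)^{-1/n}C^\circ$ satisfies $v(M)=1$ and $\int h_C^p\,d\mu_M=v(C^\circ)^{-p/n}$. By the definition of $G_p$,
\[
\Delta(S_{p,L_1},\mu_2,\ldots,\mu_n)\geq G_p(L_1)\,\Delta(\mu_M,\mu_2,\ldots,\mu_n).
\]
We do this successively in the first $n-1$ arguments. We obtain convex bodies $M_i$ with $v(M_i)=1$ such that
\[
\tilde I_p(\many L)\geq\Delta(\mu_{M_1},\ldots,\mu_{M_{n-1}},S_{p,L_n})\prod_{i=1}^{n-1}G_p(L_i).
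\]
Let $N=\kappa^{-1}N_p(\mani M)$, so that $v(N)\geq1$ by \eqref{main2}. Polar coordinates and \eqref{minkowski} give
\[
\Delta(\mu_{M_1},\ldots,\mu_{M_{n-1}},S_{p,L_n})=\Delta_0\int h_N^p\,dS_{p,L_n}\geq\Delta_0\,n\omega_n\,v(L_n)^{\frac{n-p}n}.
\]
Dividing by $(n\omega_n)^n\Delta_0$ finishes the proof.
\end{proof}

\section{Open problems}\label{sec_open}

Corollary \ref{cor_dual} falls short of the dual inequality proposed by Haddad, since only one of its $n$ factors is a volume.

\begin{problem}[{\cite[Problem 1]{Ha}}]
Is it true that, for $1\leq p<n$,
\[
\tilde I_p(\many L)\geq\tilde I_p(B,\ldots,B)\prod_{i=1}^nv(L_i)^{\frac{n-p}n}\ ?
\]
\end{problem}

The case $p=1$ is Petty's conjecture, treated in \cite{CFLXX,OA}. We do not settle the problem here. The obstacle to our method is that the surface area measures of polytopes are atomic, so the analogue of $W_p$ has volume zero and \eqref{bp} gives no information.

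Theorem \ref{thm_moments} compares exponents that differ by $2$, because its proof differentiates twice. Inequality \eqref{rsi} compares any exponent with $0$. Together they suggest the following question.

\begin{problem}
Is $s\mapsto R_s(\many L)$ non-decreasing on $[0,\infty)$?
\end{problem}

Since \eqref{sections} is an identity at $s=n-k$, a positive answer would contain the inequalities \eqref{rsi}, \eqref{sections} and \eqref{grinberg} at the same time.

\end{document}
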